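\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathscr B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

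\begin{document}

\title[Universality is an open property]{Universality is an open property of dissipative and conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A diffeomorphism of an $m$-dimensional manifold is universal if its renormalized iterates approximate every orientation-preserving embedding of the $m$-dimensional ball. We prove that, for $m\ge 9$ and $r$ large, the universal $C^r$-diffeomorphisms form a non-empty open set. We prove the same for volume-preserving diffeomorphisms. Both results come from a map which is a renormalization of itself and which attracts, under renormalization, an open set of its perturbations.
\end{abstract}

\maketitle

\section{Introduction}

Newhouse showed that robust homoclinic tangencies produce infinitely many sinks for a residual subset of an open set of diffeomorphisms \cite{New79}. The extreme form of this richness is the \emph{universal dynamics} of Bonatti and D\'iaz \cite{BD03} and Turaev \cite{Tur03}, where one map contains approximations of all maps of the same dimension. Universal maps are residual in certain open sets \cite{BD03,GTS07,Tur15}. Mints and Turaev recently proved that universality restricted to one or two dimensions is residual in Newhouse domains of any dimension \cite{MT26}.

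A residual set can be small in every other sense, and it was conjectured that these phenomena are exceptional \cite{PS96,Pal00}. Berger showed that this fails for generic families of finite smoothness in the parameter \cite{Ber16,Ber17}. His tool is the \emph{degenerate unfolding} of a tangency, in which the parameter has no effect up to a given order. Barrientos and Raibekas constructed robust degenerate unfoldings of tangencies of large codimension \cite{BR21}. They expected these to lead to new phenomena, such as infinitely many attracting tori of large dimension; see \cite{BR21b} for circles. All these results still go through Baire's theorem: each new attractor is created by a new perturbation. The analytic case is described as open in \cite{BCP21,MT26}.

Here we show that in high dimension no perturbation is needed. Universality is defined by infinitely many open conditions, and we prove that a single one of them implies all the others.

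\subsection{Universal maps}
Let $\D$ be the closed unit ball of $\R^m$ and $f$ a diffeomorphism of an $m$-dimensional manifold $\M$. A \emph{renormalized iterate} of $f$ is a map
$$\psi^{-1}\circ f^n\circ\psi:\D\to\R^m,$$
where $n\ge1$ and $\psi$ is a smooth embedding into $\M$ of an open ball $U\supset \D$ with $f^n(\psi(\D))\subset\psi(U)$. Following \cite{Tur15}, $f$ is \emph{$C^r$-universal} if every orientation-preserving $C^r$-embedding $\D\to\R^m$ is a $C^r$-limit of renormalized iterates of $f$. The ball has the full dimension of $\M$, so no direction is left hyperbolic. This is stronger than universality along a central direction, as in \cite{AST17,MT26}.

In the volume-preserving category, $\psi$ is required to have constant Jacobian, and the embeddings to be approximated are those with Jacobian one.

\subsection{Robust universal dynamics}

\begin{mainthm}\label{thmA}
For every $m\ge9$ there is an integer $R$ with the following property. On every closed manifold $\M$ of dimension $m$ there is a non-empty open set $\mathscr U\subset\Diff^R(\M)$ such that, for $R\le r\le\infty$, a $C^r$-diffeomorphism is $C^r$-universal if and only if it belongs to $\mathscr U$.
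\end{mainthm}

\begin{mainthm}\label{thmB}
The same statement holds in the volume-preserving category, for any smooth volume on $\M$. Moreover, some volume-preserving polynomial automorphism of $\R^m$ is universal together with all its volume-preserving perturbations that are $C^R$-small on~$\D$.
\end{mainthm}

Thus a universal map cannot lose its universality under a small perturbation. Every $C^R$-robust phenomenon of a ball occurs for \emph{every} map in $\mathscr U$. We record some consequences.

\begin{maincor}\label{corC}
Let $\mathscr U$ be the set of Theorem~\ref{thmA}.
\begin{enumerate}[leftmargin=0.9cm]
\item Every $f\in\mathscr U$ has infinitely many sinks, infinitely many sources and, for each $1\le k<m$, infinitely many normally hyperbolic attracting periodic $k$-tori. In particular this holds at every parameter of every smooth or analytic family in $\mathscr U$.
\item For $R\le r<\infty$, the $C^r$-closure of $\mathscr U$ contains the identity.
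\end{enumerate}
\end{maincor}

The integer $R$ given by the proof is very large. We obtain nothing in dimensions below nine, in low regularity, or for symplectic maps.

\subsection{Degenerate unfoldings and renormalization}
Theorems~\ref{thmA} and~\ref{thmB} follow from Theorem~\ref{thm:conv}. It gives a universal model $F$ and an open set of maps whose renormalizations converge to~$F$.

The obstacle is that renormalization magnifies a perturbation. The model $F$ is a horseshoe whose itinerary selects the maps applied to a central variable. It has infinitely many exact self-renormalizations, and we choose one according to the perturbation. The choice of itinerary corrects the error in the central variable. It cannot correct the error in the variables that store the itinerary, which is exponentially magnified. For that error we arrange that the orbit passes many times through the same place, with effects that cancel up to a change of coordinates. The result is a degenerate unfolding with respect to all the magnified perturbations at once.

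Several ideas come from elsewhere.
\begin{itemize}[leftmargin=0.7cm]
\item Covering properties in spaces of jets are the basis of parablenders \cite{Ber16,BR21}.
\item The terms $k\sigma^{-k}$ in Lemma~\ref{lem:steer} resemble the asymptotics used in \cite{FMT07}.
\item Piecewise affine maps were used as machines by Moore \cite{Moo91}, and error correction by self-simulation is due to G\'acs \cite{Gac01}.
\item Cancelling a static error by repeating it in different frames is the principle of dynamical decoupling in quantum control \cite{VK03}.
\item Approximation by shears is due to Anders\'en and Lempert \cite{AL92}, and was brought to this subject by Turaev \cite{Tur03,Tur15}.
\end{itemize}

\subsection{Structure of the paper}
In \S\ref{sec:elem} we introduce the maps that the model reproduces exactly. The model is defined in \S\ref{sec:model}. The central errors are corrected in \S\ref{sec:central} and the others are cancelled in \S\ref{sec:cancel}. The theorems are proved in \S\ref{sec:ren}.

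\begin{notation}
We treat the general case (D) and the volume-preserving case (V) together. Holomorphic maps are always real on real points. On $\C^n$ we use the maximum norm, and $\|\cdot\|_K$ is the supremum on $K$. The pull-back of a vector field is $\Phi^*\Theta=(D\Phi)^{-1}\,\Theta\circ\Phi$.
\end{notation}

\section{Elementary maps}\label{sec:elem}

Let $n\ge3$ and $\A=\Z[1/\sqrt2]$. A \emph{first-order map} on a compact set $K\subset\C^n$ is a pair $(\Phi,\Theta)$, where $\Phi$ is biholomorphic and $\Theta$ is a holomorphic vector field near $K$. It stands for $\Phi\circ(\id+\eta\Theta)$ modulo $\eta^2$, so that
$$(\Phi_2,\Theta_2)\circ(\Phi_1,\Theta_1)=(\Phi_2\circ\Phi_1,\ \Theta_1+\Phi_1^*\Theta_2).$$
We write $\Phi$ for $(\Phi,0)$.

A \emph{switching function} $\chi$ is either the constant $1$ on $\C$, or is defined on finitely many disjoint closed discs with real centers and equals $0$ or $1$ on each. The \emph{generators} are the following, where unmentioned coordinates are unchanged:
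\begin{enumerate}[label=(E\arabic*),leftmargin=1.2cm]
\item $z_i\mapsto z_i+c\,\chi(z_k)z_j^l$, with $c\in\A$, $l\ge0$ and $j,k\ne i$;
\item $(\id,\,t\chi(z_k)\partial_i)$, with $t\in\R$ and $k\ne i$;
\item in case (D) only, $z_i\mapsto2^{\pm\chi(z_k)}z_i$ and $z_i\mapsto z_i\exp(\pm\chi(z_k)z_j)$, with $i,j,k$ distinct.
\end{enumerate}
Let $\G_n$ be the set of finite compositions of generators, restricted to compact sets on which they are defined. Let $\Gamma_n$ be the group generated by the maps in (E1) and (E3) with $\chi\equiv1$. It contains the translations by $\A^n$ and the group $SL_n(\Z)$. It also contains the diagonal matrices of determinant one whose entries are powers of $\sqrt2$, because $\mathrm{diag}(c,1/c)$ is a product of transvections over $\A$ when $c$ is a unit.

\subsection{Gluing}
Compact sets $K_1,\dots,K_p$ are \emph{separated} if their projections on some coordinate axis lie in disjoint closed discs with real centers.

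\begin{lem}\label{lem:glue}
Let $\gamma_l\in\G_n$ be defined on $K_l$. If the sets $K_l$ are separated, and so are their images, then the first-order map equal to $\gamma_l$ on each $K_l$ belongs to $\G_n$.
\end{lem}

\begin{proof}
Let $M$ be a large integer. Conditional translations of type (E1) move each $K_l$ to $K_l+lM(1,\dots,1)$. We first translate all coordinates except the separating one, and then that one, conditioning on another coordinate. The same can be done for the images.

Now translate everything so that the $l$-th set is at its original position. The other sets are then far away in every coordinate. Write $\gamma_l$ as a product of generators. Replace each switching function by one that agrees with it on the current image of $K_l$ and vanishes on the other sets. This applies $\gamma_l$ to the $l$-th set and fixes the others. Do this for each $l$, and undo the translations on the images.
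\end{proof}

\subsection{Approximation}
Let $\mathfrak g$ be the Lie algebra of real polynomial vector fields in case (D), and of the divergence-free ones in case (V).

\begin{lem}\label{lem:approx}
\begin{enumerate}[leftmargin=0.9cm]
\item For $X\in\mathfrak g$, a compact set $K$ and $\tau>0$, there is $(\id,\Theta)\in\G_n$ on $K$ with $\|\Theta-X\|_K<\tau$.
\item The restrictions of elements of $\Gamma_n$ to the real unit ball are $C^r$-dense, for every $r\geq1$, among orientation-preserving embeddings. In case (V) they are dense among embeddings with Jacobian one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak h\subset\mathfrak g$ be generated by the polynomial fields whose time-$t$ maps lie in $\Gamma_n$ for $t\in\A$. We claim that $\mathfrak h=\mathfrak g$.

Conjugating (E1) by transvections gives the fields $(z_j+\sum_{k\ne i,j}n_kz_k)^l\partial_i$ with $n_k\in\Z$. They span all fields $q\,\partial_i$ with $q$ independent of $z_i$. Put $X_H=\partial_2H\,\partial_1-\partial_1H\,\partial_2$. For $H=z_1^{a+1}q(z_3,\dots,z_n)$ and $H'=z_2^{b+1}$, the bracket $[X_H,X_{H'}]$ is a non-zero multiple of $X_{z_1^az_2^bq}$. So $\mathfrak h$ contains every $X_H$, and the analogous fields in the other coordinate planes. These span the divergence-free polynomial fields.

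In case (D), conjugate $z_1\mapsto z_1e^{z_3}$ by $z_3\mapsto z_3+tz_2$ and compose with its inverse. This gives $z_1\mapsto z_1e^{tz_2}$, so $z_1z_2\partial_1\in\mathfrak h$. The divergence of $[X_H,z_1z_2\partial_1]$ is $-\partial_1H$, which is an arbitrary polynomial. The claim follows.

For (1), let $W$ be the locally uniform closure of the real span of the fields $\Phi^*\partial_i$, $\Phi\in\Gamma_n$. Every field $\Theta$ in this span gives an element $(\id,\Theta)$ of $\G_n$. The space $W$ is $\Gamma_n$-invariant. Taking difference quotients, it is invariant under brackets with $\mathfrak h$. Hence $W\supset[\partial_1,\mathfrak g]=\mathfrak g$.

Item (2) is the standard argument of \cite{AL92}; see \cite[Lemma~2]{Tur15} for a real volume-preserving version. An embedding as in the statement is joined to the inclusion by an isotopy of such embeddings. The field generating the isotopy is approximated by one which is piecewise constant in time with values in $\mathfrak g$. By the product formulas for sums and brackets, the local flows of elements of $\mathfrak g=\mathfrak h$ are $C^r$-limits of elements of $\Gamma_n$ on compact sets.
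\end{proof}

\section{The model}\label{sec:model}

Let $d=m-6\ge3$. We write points of $\C^m$ as $(x,y,v,z)\in\C^2\times\C^2\times\C^2\times\C^d$, and $z=(\zeta,z')$ with $\zeta=(z_1,z_2)$. The variables $x,y$ carry a horseshoe and $z$ is the central variable. The variable $v$ compensates the Jacobian in case (V). Put $e=(0,1,0,\dots,0)\in\C^d$.

An \emph{extended field} on a domain of $\C^d$ is a tuple $E=(E^z,E^x,E^y,E^v)$ formed by a holomorphic vector field and three holomorphic $2\times2$ matrix functions. In case (V) we require
$$\dv E^z+\tr(E^x+E^y+E^v)=0.$$
Pull-backs act on the matrices by composition. Let $JE$ be the pair of $7$-jets of $E$ at $0$ and at $e$. Let $V$ be the real vector space of all such pairs, with a Euclidean norm, and let $n_V=\dim V$. By Hermite interpolation, the two jets can be prescribed independently and realized by a polynomial extended field. In case (V), interpolate $E^z$ to order eight and then restore the constraint by adding a scalar matrix to $E^v$.

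\subsection{Definition of the map}
The \emph{gates} are the following maps of $\C^d$, for all $i\ne j$:
\begin{itemize}[leftmargin=0.7cm]
\item the linear maps $z_i\mapsto z_i\pm z_j$, \ $z_i\mapsto z_i\pm\sqrt2z_j$, \ $z_i\mapsto2^{\pm1}z_i$ \ and \ $z\mapsto2^{\pm1}z$;
\item the maps $z_i\mapsto z_i\pm z_j^2$ and, in case (D) only, $z_i\mapsto z_i\exp(\pm z_j)$;
\item the translations $z\mapsto z\pm e$;
\item the \emph{switch}, which is the identity on $\{|z|\le\frac14\}$ and $z_1\mapsto2z_1$ on $\{|z-e|\le\frac14\}$.
\end{itemize}
The \emph{active letters} are the \emph{blank} $0$, one letter $\alpha$ for each gate $g_\alpha$, and $2n_V$ \emph{steering letters} $\beta$. To the steering letters we attach vectors $b_\beta$ running over an orthonormal basis of $V$ and its negative. For every non-blank active letter $\alpha$ we add a \emph{mirror letter} $\bar\alpha$, and we set $\bar0=0$ and $\bar{\bar\alpha}=\alpha$. Blank, steering and mirror letters have $g_\alpha=\id$.

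Number the letters by $0,\dots,A-1$. We identify a real number $\xi$ with the point $(\xi,0)\in\C^2$. Fix a power of two $\sigma\ge1000A$. The \emph{piece} of the letter $\alpha$ is the polydisc
$$|x-\alpha|\le\tfrac18,\qquad|y|\le100A,\qquad|v|\le\tfrac18,\qquad|z|\le100.$$
The switch has two pieces instead, with $|z|\le\frac18$ and $|z-e|\le\frac18$. There is also a \emph{return piece}, with $\alpha$ replaced by $A$ and with $|z|\le\frac18$. Let $P$ be the union of the pieces, and $\lambda P$ the union of the pieces scaled by $\lambda$ about their centers. We call $\frac1{10}P$ the \emph{core}. Define $F$ on $2P$ by
\begin{align*}
F(x,y,v,z)&=\big(\sigma(x-\alpha),\ \bar\alpha+y/\sigma,\ \kappa_\alpha v,\ g_\alpha(z)\big)&&\text{for the letter }\alpha,\\
F(x,y,v,\zeta,z')&=\big(y,\ A+v,\ \zeta,\ x-A,\ z'\big)&&\text{on the return piece}.
\end{align*}
Here $\kappa_\alpha=1$ in case (D) and $\kappa_\alpha=(\det Dg_\alpha)^{-1/2}$ in case (V).

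On each piece $F$ is an element of $\Gamma_m$. The two pieces of the switch, and their images, are separated by $z_2$. Otherwise the pieces are separated by the first coordinate of $x$, and their images by that of $y$. So Lemma~\ref{lem:glue} applies, and $F\in\G_m$.

\subsection{The error of a word}
We study the maps $F\circ(\id+\eta u)$, where $u=(u^x,u^y,u^v,u^z)$ is a bounded holomorphic field on $P$. In case (V), $u$ is divergence-free. For real numbers $x,y$ define the extended field
$$\hat u(x,y)=\big(u^z,\ \partial_xu^x,\ \partial_yu^y,\ \partial_vu^v\big)(x,y,0,\cdot\,).$$

Let $\omega=\alpha_1\dots\alpha_n$ be a word. A \emph{context} is a pair $(x_{n+1},y_1)\in[0,2A]^2$. It determines the \emph{reference orbit}
$$x_t=\alpha_t+x_{t+1}/\sigma,\qquad y_{t+1}=\bar\alpha_t+y_t/\sigma .$$
Put $G_t=g_{\alpha_{t-1}}\circ\dots\circ g_{\alpha_1}$. The \emph{error} of $\omega$ is
$$E_\omega=\sum_{t=1}^nG_t^*\,\hat u(x_t,y_t).$$
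The context is $(0,0)$ unless stated otherwise. The mirror of $\omega$ is $\bar\omega=\bar\alpha_n\dots\bar\alpha_1$.

A word is \emph{$\ell$-padded} if it begins and ends with $\ell$ blanks. We will repeatedly use the following remark.
\begin{equation}\label{eq:context}
\parbox{0.86\textwidth}{A neighboring word that meets $\omega$ with $\ell$ blanks changes its context by $O(\sigma^{-\ell})$. At distance $k$ from the junction, the reference orbit changes by $O(\sigma^{-\ell-k})$.}
\end{equation}

\subsection{Steering}
For a steering letter let $x_\beta=\beta/(1-\sigma^{-1})$ and $y_\beta=\bar\beta/(1-\sigma^{-1})$. Both are positive. Choose a polynomial extended field $E_\beta$ with $JE_\beta=b_\beta$. We fix a field $w$ on $2P$ that vanishes on the non-steering pieces and, on the piece $\beta$, is polynomial with
$$\hat w(x,y)=\varphi(x,y)E_\beta,\qquad\varphi(x,y)=1+(x-x_\beta)(y-y_\beta).$$
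To construct it, write $x=(\xi_1,\xi_2)$ and $y=(\upsilon_1,\upsilon_2)$, and evaluate $\varphi$ at $(\xi_1,\upsilon_1)$. Take
$$w^z=\varphi E^z_\beta,\qquad w^v=\varphi E_\beta^vv,\qquad w^x=E^x_\beta\cdot\Big(\int\varphi\,d\xi_1,\ \varphi\xi_2\Big),$$
and define $w^y$ like $w^x$. In case (V) the divergence vanishes on $\{\xi_2=\upsilon_2=0\}$. We remove it by adding terms of second order in $(\xi_2,\upsilon_2)$, which do not change $\hat w$.

Let $\B$ be the set of fields $u$ as above with $\|u-w\|_P\le\theta$. The next lemma fixes $\theta$. From now on all estimates are uniform in $u\in\B$.

\begin{lem}\label{lem:steer}
There are $\theta,C>0$ such that, for all $u\in\B$, $b\in V$ and $\ell\ge1$, there is an $\ell$-padded word $B$ of blanks and steering letters with
$$\mathrm{length}(B)\le C(|b|+\ell^2)\qquad\text{and}\qquad|JE_B-b|\le C2^{-\ell}.$$
The same holds with $E_B+E_{\bar B}$ in place of $E_B$.
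\end{lem}

We call such a word a \emph{block}.

\begin{proof}
We have $JE_B=\sum_t\phi_{\alpha_t}(x_t,y_t)$, where $\phi_\alpha=J\hat u$ on the piece $\alpha$. By Cauchy's estimates,
\begin{equation}\label{eq:phi}
\phi_0=O(\theta),\qquad\phi_\beta=\varphi\,b_\beta+O(\theta)\qquad\text{in the $C^2$-norm.}
\end{equation}
The letter $\bar\alpha_t$ of $\bar B$ is read at the point $(y_{t+1},x_{t+1})$. So $J(E_B+E_{\bar B})$ is the same sum for the functions $\phi_\alpha(x,y)+\phi_{\bar\alpha}(\bar\alpha+y/\sigma,\sigma(x-\alpha))$. These also satisfy \eqref{eq:phi}, which is all we use.

Consider one run $\beta^k$ in a bi-infinite sequence of blanks. At its $t$-th letter,
$$x_t-x_\beta=-x_\beta\sigma^{-(k+1-t)},\qquad y_t-y_\beta=-y_\beta\sigma^{-(t-1)},$$
so the product of these differences is $x_\beta y_\beta\sigma^{-k}$. Expand $\phi_\beta$ at $(x_\beta,y_\beta)$ as a constant, plus a function of $x$, plus a function of $y$, plus $(x-x_\beta)(y-y_\beta)(b_\beta+O(\theta))$. The two functions of one variable are $O(\theta)$ in the $C^1$-norm. Their sums over the run equal a constant plus $O(\theta\sigma^{-k})$. The same holds for the sum of $\phi_0-\phi_0(0,0)$ over the blanks. Hence the run contributes
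$$k\,\phi_\beta(x_\beta,y_\beta)+a_\beta+I_\beta(k),\qquad I_\beta(k)=h_\beta(k)\,(b_\beta+O(\theta)),\quad h_\beta(k)=x_\beta y_\beta\,k\sigma^{-k},$$
with $a_\beta=O(\theta)$ independent of $k$.

Now let $B$ consist of $O(\ell)$ runs, with $\ell$ blanks between them and at both ends. Then $JE_B$ is the sum of these contributions, plus $\phi_0(0,0)$ for each blank, plus $O(\ell^2\sigma^{-\ell})$. Indeed, \eqref{eq:context} applies, and on the blanks between two runs the mixed term of $\phi_0$ is $O(x_ty_t)=O(\sigma^{-\ell})$.

For each $\beta$ take $C_1\ell$ pairs of runs of length $\ell$ and one extra run of length $\ell$. The constant $C_1$ is chosen below. Since $\phi_\beta(x_\beta,y_\beta)=b_\beta+O(\theta)$, we can add $O(|b|+\ell^2)$ letters to the extra runs so that $\varrho=b-JE_B$, computed without the $I$-terms and the remainder, satisfies $|\varrho|\le C_0$. Here $C_0$ does not depend on $\ell$ or $C_1$.

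Replacing the lengths $(\ell,\ell)$ of a pair by $(k,2\ell-k)$, with $1\le k\le\ell$, adds $I_\beta(k)+O(\ell\sigma^{-\ell})$ to the sum. Suppose $|\varrho|>C2^{-\ell}$, with $C$ large. Choose $\beta$ with $\langle\varrho,b_\beta\rangle\ge|\varrho|/\sqrt{n_V}$, and the least $k$ with $h=h_\beta(k)\le|\varrho|/(4\sqrt{n_V})$. Then $k\le\ell$. Also $h\ge c|\varrho|$ for a constant $c>0$, because $|\varrho|\le C_0$ and consecutive values of $h_\beta$ have ratio at least $1/\sigma$. If $\theta$ is small,
$$|\varrho-I_\beta(k)|^2\le|\varrho|^2-\frac{h|\varrho|}{2\sqrt{n_V}}\le(1-c')|\varrho|^2$$
for a constant $c'>0$. Replace $\varrho$ by $\varrho-I_\beta(k)$ and repeat with a new pair. For suitable $C_1$, at most $C_1\ell$ steps give $|\varrho|\le C2^{-\ell}$. The neglected terms add up to $O(\ell^2\sigma^{-\ell})=O(2^{-\ell})$.
\end{proof}

\section{Correction of the central errors}\label{sec:central}

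We show that every element of $\G_d$ is produced by a word, at a small scale and with a prescribed error. Throughout, $s=2^{-N}$ is small and $L=8N$. We also write $s$ for the homothety of ratio $s$.

\begin{defi}\label{def:real}
A first-order map $(\Phi,\Theta)$ on $K\subset\C^d$ is \emph{realized with accuracy $\tau$} if there is $C$ such that, for all small $s$ and all $u\in\B$, some $L$-padded word $\omega$ of active letters satisfies:
\begin{enumerate}[leftmargin=0.9cm]
\item its length $n$ is at most $Cs^{-2}$;
\item for each $t$, the set $G_t(sK)$ lies in the $z$-projection of the core of the letter $\alpha_t$, and on $K$ we have $\|(D(G_t\circ s))^{-1}\|\le Cs^{-2}$ and $(\det DG_t)\circ s\ge s/C$;
\item $G_{n+1}\circ s=s\circ\Phi$ near $K$, and $\|s^*E_\omega-(\Theta,0,0,0)\|_K\le\tau$.
\end{enumerate}
It is \emph{realizable} if this holds for every $\tau>0$.
\end{defi}

Suppose $(\Phi_1,\Theta_1)$ is realized on $K$ with accuracy $\tau_1$, and $(\Phi_2,\Theta_2)$ on $\Phi_1(K)$ with accuracy $\tau_2$. Concatenate the words. By \eqref{eq:context} the junction costs $O(s^{-2}\sigma^{-L})$. So the composition is realized with any accuracy larger than
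\begin{equation}\label{eq:comp}
\tau_1+\max\{1,\|(D\Phi_1)^{-1}\|_K\}\,\tau_2 .
\end{equation}
In particular, compositions of realizable maps are realizable.

We will use the following consequence of Cauchy's estimates. If an extended field is bounded by $M$ on a polydisc of fixed radius, and its $7$-jet at the center has size at most $\varepsilon$, then it is $O(\varepsilon+M\rho^8)$ at distance $\rho$ from the center.

\subsection{Gates at the origin}
Let $g$ be a gate other than the translations and the switch. The error of $0^Lg0^L$ is $O(N)$. Precede this word by a block with $\ell=L$ that cancels its jet at $0$. We obtain the \emph{corrected gate}. It has length $O(N^2)$, it acts as $g$, and its error is
\begin{equation}\label{eq:corr}
O(N^2s^8)\quad\text{on }\{|z|\le Cs\}.
\end{equation}
By \eqref{eq:context}, this remains true when it is placed between $L$-padded words.

\begin{lem}\label{lem:origin}
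The gates other than the translations and the switch, and the maps $(\id,t\partial_i)$, are realizable on every compact set.
\end{lem}

\begin{proof}
A linear gate is realized by its corrected gate.

For $z_i\mapsto z_i\pm z_j^2$, halve $z_i$ $N$ times, apply the gate, and double $z_i$ $N$ times, always with corrected gates. The result is $sZ\mapsto s\Phi(Z)$. By \eqref{eq:corr} the rescaled error is $O(N^3s^8s^{-2})$.

For $z_i\mapsto z_i\exp(\pm z_j)$, repeat the corrected gate $1/s$ times. The rescaled error is $O(s^{-1}N^2s^8s^{-1})$.

For $(\id,t\partial_i)$, take a block with $\ell=L$ whose target at $0$ is the jet of $(st\partial_i,0,0,0)$. Conditions (1) and (2) are clear in all cases.
\end{proof}

\subsection{Gates at unit scale}
For the gates $z+e$, $z-e$ and the switch, let $K_\rho$ be the $\rho$-neighborhood of $\{0\}$, $\{e\}$ and $\{0,e\}$ respectively.

\begin{lem}\label{lem:site}
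For every small $\rho$, each of these gates $g$ is realized on $K_\rho$ with accuracy $\rho^3$.
\end{lem}

\begin{proof}
Let $\ell=\lceil8\log_2(1/\rho)\rceil$. The constants below do not depend on $\rho$ or $s$, and we let $s\to0$ with $\rho$ fixed. Let $U$ consist of $L$ blanks, $N$ letters $z\mapsto2z$, and $\ell$ blanks. Let $U'$ consist of $\ell$ blanks, $N$ letters $z\mapsto z/2$, and $L$ blanks. The word will be
$$B_1\,U\,B_2\,(0^\ell g0^\ell)\,U'\,B_3 .$$

We have $s^*E_U=\sum_t\lambda_t^*\hat u(x_t,y_t)$, where the homotheties $\lambda_t\in[s,1]$ satisfy $\sum\lambda_t=O(\ell)$. Let $E_1$ consist of the affine part at $0$ of the vector component of $s^*E_U$ and the values at $0$ of its matrix components. This is an extended field, and
$$s^*E_U-E_1=O\Big(\sum_t\lambda_t\Big)=O(\ell)\quad\text{on }\{|z|\le3\}.$$
The coefficients of $(s^{-1})^*E_1$ are $O(N)$. Let $B_1$ be an $L$-padded block that cancels its jet at $0$. Then $s^*E_{B_1}+E_1=O(N^2s^7)$ on $\{|z|\le3\}$. Choose $B_3$ in the same way for $U'$.

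What remains, apart from $B_2$, is an extended field of size $O(\ell)$ on the $\frac1{10}$-neighborhood of the centers of $K_\rho$. Let $B_2$ be an $\ell$-padded block that cancels its jets at these centers. It has length $O(\ell^2)$. The total is then $O(2^{-\ell}+\ell^2\rho^8)+o(1)$ on $K_\rho$.

It remains to count the junctions. Those with $L$ blanks cost $o(1)$. At distance $k$ from a junction with $\ell$ blanks, the pull-back magnifies by $O(2^k)$, so by \eqref{eq:context} such a junction costs $O(\sigma^{-\ell})$. The total error is less than $\rho^3$ for small $\rho$ and $s$.
\end{proof}

\subsection{Realization of elementary maps}

\begin{prop}\label{prop:real}
Every element of $\G_d$ is realizable.
\end{prop}

\begin{proof}
It suffices to treat the generators on a fixed compact set $K$. We may conjugate by linear gates, and in particular by $SL_d(\Z)$. Constants below depend on $K$ but not on $\rho$.

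\emph{Translations.} Let $M$ be a power of two with $M\rho$ between two large constants. Conjugating Lemma~\ref{lem:site} by $M$ and using \eqref{eq:comp}, we realize $z\mapsto z+Me$ near $K$, and its inverse near $K+Me$, with accuracy $O(\rho^2)$. The map $z_1\mapsto z_1+z_2/M$ is realizable and has bounded distortion. Its commutator with this translation is $z_1\mapsto z_1\pm1$. Letting $\rho\to0$, the unit translations are realizable.

\emph{Shears.} Conjugation by dilations multiplies the coefficient of a shear by a power of $2$, and composition adds coefficients. From $(z_2+z_3)^2-z_2^2-z_3^2$ we therefore obtain $z_1\mapsto z_1+z_2z_3$. Its commutator with $z_2\mapsto z_2+z_3^l$ adds $\pm z_3^{l+1}$ to $z_1$. A commutator with $z_1\mapsto z_1+\sqrt2z_2$ supplies the factor $\sqrt2$. By induction, (E1) is realizable when $\chi\equiv1$.

\emph{Conditional dilations.} By Runge's theorem, there is $p\in\A[z_3]$ with $|p-\chi|\le\rho/2$ on fixed discs slightly larger than those of $\chi$. Let $\lambda$ be a power of two, comparable to $\rho$, with $\lambda K\subset\{|z|\le\rho/2\}$. The map
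$$h(z)=\lambda z+p(z_3)\,e$$
and its inverse are realizable. Moreover, $h(K)$ lies in the $\rho$-neighborhood of $\{0,e\}$, and $\|(Dh)^{-1}\|_K=O(1/\rho)$. Conjugating the switch by $h$ gives exactly $z_1\mapsto2^{\chi(z_3)}z_1$. By \eqref{eq:comp} the accuracy is $O(\rho^2)$, so this map is realizable. So is its inverse, since $2^{-\chi}=2^{-1}2^{1-\chi}$. This holds in both cases (D) and (V).

\emph{The other conditional generators.} Conjugating $z_i\mapsto z_i+q$ by $z_i\mapsto2^\chi z_i$ gives $z_i\mapsto z_i+2^\chi q$. Since $2^\chi-1=\chi$, composing with $z_i\mapsto z_i-q$ gives (E1). The same argument gives (E2). Conjugating by $z_j\mapsto2^\chi z_j$ gives the exponentials in (E3).
\end{proof}

\section{Cancellation of the remaining errors}\label{sec:cancel}

Let $\psi$ be an affine automorphism of $\C^m$ and $n\ge1$. The pair $(\psi,n)$ is \emph{admissible} on a compact set $K$ if $F^t(\psi(K))$ lies in the core for $0\le t<n$. Its \emph{first variation} is
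$$X_u(\psi,n)=\sum_{t=0}^{n-1}(F^t\circ\psi)^*u .$$
For $f=F\circ(\id+\eta u)$ we then have
$$\psi^{-1}f^n\psi=(\psi^{-1}F^n\psi)\circ\big(\id+\eta X_u(\psi,n)+O(\eta^2)\big).$$

\subsection{One return}
We use rescaled coordinates $(a,b,c,Z)\in\C^2\times\C^2\times\C^2\times\C^d$, with $Z=(\zeta,z')$. The four variables $a,b,c,\zeta$ are called \emph{slots}. Put $\Pi(a,b,c,\zeta,z')=(b,c,\zeta,a,z')$.

A vector field is \emph{blind} if its $z'$-component vanishes and the component in each slot is given by a function of the other variables only. Blind fields are divergence-free.

\begin{prop}\label{prop:pass}
Let $(\Phi,\Theta)\in\G_d$ be defined on $K$, let $\tau,R_1>0$, and put
$$\hat K=\{|a|,|b|,|c|\le R_1\}\times K,\qquad\hat\Phi=\Pi\circ(\id\times\Phi).$$
There is a finite set of pairs $(\iota,n)$, admissible on $\hat K$, with $\iota^{-1}F^n\iota=\hat\Phi$ near $\hat K$, such that for each $u\in\B$ one of them satisfies
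$$\big\|X_u(\iota,n)-(0,0,0,\Theta)-\N_0-\hat\Phi^*\N_1\big\|_{\hat K}\le\tau .$$
Here $\N_0$ and $\N_1$ are blind holomorphic fields on $\hat K$ and $\hat\Phi(\hat K)$, bounded uniformly in $u$.
\end{prop}

The fields $\N_0$ and $\N_1$ may be extremely large.

\begin{proof}
\emph{The word.} Let $\Omega'$ realize $(\Phi,\Theta)$ with a small accuracy $\tau'$. Let $U$ double each of $z_1,z_2$ a total of $4N$ times by corrected gates, and let $U'$ halve them in the same way. Put
$$\Omega=0^L\,B_0\,U\,\Omega'\,U',\qquad\omega=\Omega\,B_1\,\bar B_1\,\bar\Omega,$$
where $B_0,B_1$ are $L$-padded blocks chosen below. Let $n-1$ be the length of $\omega$, and use the context $x_n=y_1=A$. The $n$-th step takes place in the return piece, and we include its term $G_n^*\hat u(x_n,y_n)$ in $E_\omega$.

Let $B_0$ cancel the jet at $0$ of the error of the initial blanks in this context. The letters of $\bar\Omega$ have trivial gates. Together with the return step they produce an error of size $O(s^{-2})$. By the second part of Lemma~\ref{lem:steer}, choose $B_1$ of length $O(s^{-2})$ so that $B_1\bar B_1$ cancels its jet at $0$. Thus $n=O(s^{-2})$.

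Let $\Lambda(\zeta,z')=(s^5\zeta,sz')$. Outside $\Omega'$ the central variable is $O(s)$, and the pull-back magnifies by $O(s^{-5})$. By \eqref{eq:corr} and \eqref{eq:context}, the error produced outside $\Omega'$ is $O(s^{-2}s^8s^{-5})$. Hence
\begin{equation}\label{eq:Eomega}
\|\Lambda^*E_\omega-(\Theta,0,0,0)\|_K\le\tau'+O(s).
\end{equation}

\emph{The chart.} Since $\bar\omega=\omega$, we have $y_n=x_1$. Define
$$\iota(a,b,c,Z)=\big(x_1+s^5\sigma^{-(n-1)}a,\ A+s^5b,\ s^5c,\ \Lambda Z\big).$$
For $1\le t\le n$,
$$F^{t-1}\iota(a,b,c,Z)=\big(x_t+\lambda_ta,\ y_t+\mu_tb,\ \kappa_tc,\ G_t(\Lambda Z)\big),$$
where $\lambda_t=s^5\sigma^{-(n-t)}$ and $\mu_t=s^5\sigma^{-(t-1)}$. In case (D), $\kappa_t=s^5$. In case (V), $\kappa_t=s^5(\det DG_t)^{-1/2}$ is locally constant, and it is at most $s^5$ by Definition~\ref{def:real}(2), because $U$ has Jacobian $s^{-8}$. In both cases $\kappa_n=s^5$, since $\det D\Phi=1$ in case (V). So $(\iota,n)$ is admissible for small $s$. Applying the return piece gives $\iota^{-1}F^n\iota=\hat\Phi$.

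\emph{The components $a,b,c$.} Write $z_t=G_t(\Lambda Z)$. By Taylor's formula, the $a$-component of the $t$-th term of the first variation is
$$\lambda_t^{-1}u^x(x_t,\,y_t+\mu_tb,\,\kappa_tc,\,z_t)+\partial_xu^x(x_t,y_t,0,z_t)\,a+O(s^5).$$
The first summand does not depend on $a$, and we put it into $\N_0$. By \eqref{eq:Eomega}, the other summands add up to $O(\tau'+s)$. The components $b$ and $c$ are treated in the same way.

\emph{The component $Z$.} At $a=b=c=0$ this component is the vector part of $\Lambda^*E_\omega$, which is estimated in \eqref{eq:Eomega}. We examine the dependence on $a,b,c$. Each step of $\Omega'$ contributes $O(s^{-2}s^5)$, which gives a total of $O(s)$.

Before $\Omega'$ we have $z_t=(\varsigma_t\zeta,sz')$ with $s^5\le\varsigma_t\le s$. Such a step contributes $O(s^4)$ to the $z'$-component. To the $\zeta$-component it contributes
$$\varsigma_t^{-1}\big[u^\zeta(x_t+\lambda_ta,y_t+\mu_tb,\kappa_tc,\varsigma_t\zeta,sz')-u^\zeta(x_t,y_t,0,\varsigma_t\zeta,sz')\big].$$
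This differs by $O(s^5)$ from its value at $\zeta=0$, and we put that value into $\N_0$. After $\Omega'$ the same computation applies with $\Phi(Z)$ in place of $Z$. As $\Pi$ permutes the slots, it gives the term $\hat\Phi^*\N_1$.

Now fix $\tau'$ and then $s$ small enough. The words have bounded length, so there are finitely many of them.
\end{proof}

\subsection{Many returns}
We now cancel the blind fields. Each slot will contain data multiplied by a matrix, and this matrix is determined by a clock stored in the same slot. A blind field cannot see that clock.

\begin{prop}\label{prop:sim}
Let $(G,\Theta)\in\G_m$ be defined on $K$, let $\tau>0$, and let $\Delta$ be a sufficiently large polydisc centered at $0$. There is a finite set of pairs $(\psi,n)$, admissible on $K$, with $\psi(\Delta)$ in the core and $\psi^{-1}F^n\psi=G$ near $K$, such that for each $u\in\B$ one of them satisfies
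$$\big\|X_u(\psi,n)-\Theta-(G^*Y-Y)\big\|_K\le\tau .$$
Here $Y$ is a divergence-free holomorphic field on $\Delta$, bounded uniformly in $u$.
\end{prop}

\begin{proof}
\emph{The program.} Write points as $q=(q_1,\dots,q_4,q')\in(\C^2)^4\times\C^{d-2}$. We can factor
$$(G,\Theta)=\gamma_T\circ\dots\circ\gamma_1,$$
where each $\gamma_i$ is a generator involving only $(q_k,q')$ for one index $k$, its \emph{owner}. Indeed, a generator involves at most three coordinates, and an even permutation moves them into $(q_1,q')$. Such a permutation is a product of transvections. A transvection between two different $q_k$ is a commutator of two transvections involving $q'$.

Let $H=5\cdot7\cdot9\cdot11$. Adding identities, we assume $\gamma_i=\id$ for $i\le H+1$ and for $i\ge T-H$. Extend $(\gamma_i)$ periodically to $i\in\Z$. We require that $\Delta$ contain in its interior the images of $K$ under all partial products.

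\emph{The clocks.} Let $(p_1,\dots,p_4)=(5,7,9,11)$. Choose functions $\nu_k:\Z/p_k\to\{\pm1\}$ with sum $1$. Each level set has at least two elements, so it splits into pairs and triples. Assign the matrices $\pm I$ to each pair, and the three powers of an element of order three to each triple. This gives $\mathsf m_k:\Z/p_k\to SL_2(\Z)$ with
\begin{equation}\label{eq:mask}
\sum_{j:\ \nu_k(j)=\pm1}\mathsf m_k(j)^{-1}=0\qquad\text{for both signs.}
\end{equation}

A \emph{state} is $S=(\phi,i,j_1,\dots,j_4)\in\Z/8\times\Z\times\prod_k\Z/p_k$. Its \emph{resident} is the index $k\equiv\phi+1\pmod4$. Its \emph{direction} is $\nu=\prod_k\nu_k(j_k)$. Its \emph{label} is
$$\big(\phi,\ i\bmod T,\ \nu_1(j_1),\dots,\nu_4(j_4)\big).$$
A \emph{move} increases $\phi$ by one and acts as follows.
\begin{itemize}[leftmargin=0.7cm]
\item For $\phi=0,1,2,3$, let $\gamma=\gamma_{i+1}$ if $\nu=1$ and $\gamma=\gamma_i^{-1}$ if $\nu=-1$. If the resident owns $\gamma$, apply $\gamma$ to $q$. If $\phi=3$, also replace $i$ by $i+\nu$.
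\item For $\phi=4,5,6,7$, increase the clock $j_k$ of the resident by one.
\end{itemize}
The move depends only on the label and the resident's clock, and it is injective on these data.

Eight moves advance all clocks by one and change $i$ by $\nu$. The sum of $\nu$ over all $H$ positions of the clocks is $\prod_k\sum_j\nu_k(j)=1$. So $8H$ moves restore the clocks and increase $i$ by one. Consequently \emph{all states lie on a single orbit}.

Start from the state $S_0=0$ and make $8HT$ moves. We visit each state modulo $T$ exactly once, and $-H\le i\le T+H$ throughout. Since forward and backward moves cancel, the first-order map applied to $q$ is $(G,\Theta)$. Let $\Psi_S$ be the map applied on arrival at $S$. It is a partial product of the $\gamma_i$ and depends only on $i$ and the label. We define $\Psi_S$ by the same rule for all states with $-H\le i\le T+H$. It equals $\id$ for $i\le H$ and $G$ for $i\ge T-H$.

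\emph{The encoding.} Let $M$ be a large integer, and number the labels by distinct integers. Represent $j_k$ in $\{0,\dots,p_k-1\}$. For a state $S$ with resident $k$ define an affine map $\pi_S:q\mapsto(a,b,c,\zeta,z')$ as follows. The slots $\zeta,a,b,c$ contain
$$\mathsf m_l(j_l)\,q_l+(Mj_l,0)\qquad\text{for }l=k,\ k+1,\ k+2,\ k+3\pmod4$$
respectively. The variable $z'$ is $q'$, with $20M$ times the number of the label added to its first coordinate.

Define a first-order map $(\Phi,\Theta')$ of $Z=(\zeta,z')$, with one piece for each label and each value of the resident's clock. On that piece it decodes $(q_k,q')$, applies the generator prescribed by the move, and encodes the result for the next state. The piece consists of the encodings of the points in the projection of $\Delta$ at which that generator is defined. For large $M$, the pieces are separated by $z_1+z_3$, and so are their images. By Lemma~\ref{lem:glue}, after conjugating by a transvection, $(\Phi,\Theta')\in\G_d$. If $S'$ follows $S$, then $\hat\Phi\circ\pi_S$ equals $\pi_{S'}$ composed with the applied map, and the same holds for the first-order parts.

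Apply Proposition~\ref{prop:pass} to $(\Phi,\Theta')$, with $R_1$ large and a small accuracy $\tau'$. For $u\in\B$ it gives a pair $(\iota,n')$. Put
$$\psi=\iota\circ\pi_{S_0},\qquad n=8HTn'.$$
Then $(\psi,n)$ is admissible on $K$, $\psi(\Delta)$ lies in the core, and $\psi^{-1}F^n\psi=G$. In the first variation, the terms $\Theta'$ add up to $\Theta$. The remainders add up to $O(\tau')$, with a constant fixed before $\tau'$.

\emph{The blind terms.} Put $\N=\N_0+\N_1$ and $\N_S=\pi_S^*\N$, which depends only on $S$ modulo $T$. The blind terms add up to
\begin{equation}\label{eq:blind}
\sum_{S\text{ visited}}\Psi_S^*\N_S+(G^*Y_1-Y_1),\qquad Y_1=\pi_{S_0}^*\N_1,
\end{equation}
where the final state is not counted as visited. We claim that
\begin{equation}\label{eq:zero}
\sum_{S:\ 0\le i<T}\Psi_S^*\N_S=0 .
\end{equation}
Fix $i$ and the label, which fixes $\Psi_S$. Fix also an index $l$ and all clocks except $j_l$. As $j_l$ runs through its level set of $\nu_l$, the point $\pi_S(q)$ changes only in the slot of $q_l$. By blindness, the $q_l$-component of $\N_S(q)$ is $\mathsf m_l(j_l)^{-1}$ times a vector independent of $j_l$. By \eqref{eq:mask} its sum is zero. The $q'$-component vanishes, so \eqref{eq:zero} follows.

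Subtract \eqref{eq:zero} from the sum in \eqref{eq:blind}. Only visited states with $i<0$ or $i\ge T$ remain, each paired with its translate by $T$ or $-T$. Those of the first kind give $\N_S-G^*\N_S$, and those of the second kind give $G^*\N_S-\N_S$. Thus \eqref{eq:blind} equals $G^*Y-Y$, where
$$Y=Y_1+\sum_{S\text{ visited},\ i\ge T}\N_S-\sum_{S\text{ visited},\ i<0}\N_S .$$
All generators near these states are trivial, so $Y$ is defined on $\Delta$. It is a sum of affine pull-backs of blind fields, and hence divergence-free.
\end{proof}

\section{Robust universal dynamics}\label{sec:ren}

Let $Q$ and $Q'$ be the sets of real points of $\frac12P$ and $\frac34P$. On each piece we measure vectors in the norm whose unit ball is the piece translated to the origin. Write $[\xi]_j=\sup\|D^j\xi\|$ and $\|\xi\|_j=\max_{i\le j}[\xi]_i$. In case (V), all maps $f$ below have Jacobian one.

\subsection{Convergence of renormalization}

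\begin{thm}\label{thm:conv}
There are an integer $R$, a number $\eta_0>0$ and a $C^R$-neighborhood of $F\circ\exp(\eta_0w)$, among maps $Q\to\R^m$, with the following property. If $f$ lies in this neighborhood and is of class $C^r$, with $R\le r\le\infty$, then there are integers $n_k$ and analytic charts $\Psi_k$, with values in $Q$, such that
$$\Psi_k^{-1}\circ f^{n_k}\circ\Psi_k\longrightarrow F\quad\text{in }C^r(Q).$$
In case (V) the charts have constant Jacobian.
\end{thm}

\begin{proof}
\emph{One step.} By Lemmas~\ref{lem:approx} and~\ref{lem:glue}, there is $(F,\Theta)\in\G_m$ on $2P$ with $\|\Theta-w/2\|_{2P}\le\theta/8$. Apply Proposition~\ref{prop:sim} with $\tau=\theta/8$. For $u\in\B$ we obtain $(\psi,n)$, from a finite set, and $Y$. The field
$$X=2\big(X_u(\psi,n)-F^*Y+Y\big)$$
satisfies
\begin{equation}\label{eq:X}
\|X-w\|_{2P}\le\theta/2 .
\end{equation}
In case (V) it is divergence-free, because $F$ and $\psi$ have constant Jacobian.

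Consider $f=F\circ(\id+\eta u+\xi)$, where $\eta>0$ and $\|\xi\|_1$ are small. Let $h$ be the time-$\eta$ map of $Y$, which preserves volume. The map
$$\mathcal Rf=(\psi h)^{-1}\circ f^n\circ(\psi h)$$
is defined on $Q'$, and the corresponding orbits stay in $Q$. Write
$$\mathcal Rf=F\circ\big(\id+\tfrac\eta2X+\xi^\sharp\big).$$
We claim that there is $A_0$ such that, for every $j\ge2$ and some $C_j$,
\begin{equation}\label{eq:LY}
\|\xi^\sharp\|_{j}\le A_05^{-j}[\xi]_j+C_j\big(\|\xi\|_{j-1}+\eta^2\big)\qquad\text{if }\|\xi\|_{j-1}\le1 .
\end{equation}
Here $\xi^\sharp$ is measured on $Q'$ and $\xi$ on $Q$. The required smallness of $\eta$ and $\|\xi\|_1$ does not depend on $j$.

For $\xi=0$ all maps are holomorphic. Conjugation by $h$ adds $\eta(Y-F^*Y)$ to the first-order term, so $\xi^\sharp=O(\eta^2)$ on $P$. Cauchy's estimates give \eqref{eq:LY} in this case.

For general $\xi$, note that $F^t\psi$ maps each piece of $2P$ into the core. By Cauchy's estimates, $\|D(F^t\psi)\|\le\frac1{10}$ on $P$. Hence $\|D(f^t\psi h)\|\le\frac15$ on $Q'$ for $t<n$. Expand $D^j\mathcal Rf$ by the Fa\`a di Bruno formula. There is one term containing $D^j\xi$ for each $t<n$. It consists of $D^j\xi$, evaluated on $j$ copies of $D(f^t\psi h)$, followed by first derivatives of the remaining maps. Together these terms are bounded by $A_05^{-j}[\xi]_j$, with $A_0$ independent of $j$. All other terms, and all derivatives of lower order, are polynomials in derivatives of $\xi$ of order less than $j$ and in derivatives of analytic maps along the orbit. They differ from their values at $\xi=0$ by $O(\|\xi\|_{j-1})$. This proves \eqref{eq:LY}.

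\emph{An invariant class.} Choose $R\ge2$ with $2A_05^{-R}\le\frac19$. Then choose $\varepsilon\in(0,1)$ with $2C_R\varepsilon\le\frac19$. For a small $\delta>0$, let $\mathscr V_\eta$ be the set of $C^R$-maps on $Q$ of the form
$$f=F\circ(\id+\eta u+\xi),\qquad u\in\B,\quad\|\xi\|_R\le\delta\eta,\quad\|\xi\|_{R-1}\le\varepsilon\delta\eta .$$
We claim that $\mathcal R$ maps $\mathscr V_\eta$ into $\mathscr V_{\eta/2}$ when $\eta$ is small.

Put $\xi_1=2\xi^\sharp/\eta$. By \eqref{eq:LY}, $\|\xi_1\|_R\le\delta/3$ for small $\eta$. Mollify $\xi_1$ at a scale depending only on $\varepsilon$. We obtain $\xi_2$, defined near $Q$, with
$$\|\xi_1-\xi_2\|_R\le2\delta/3,\qquad\|\xi_1-\xi_2\|_{R-1}\le\varepsilon\delta/3,\qquad\|\xi_2\|_{R+1}=O(\delta).$$
In case (V), $\mathcal Rf$ preserves volume and $\dv X=0$, so $\dv\xi_1=O(\eta)$ uniformly. Subtracting a primitive of $\dv\xi_2$ from the first component makes $\xi_2$ divergence-free. This changes it by $O(\eta)$ in the $C^{R+1}$-norm.

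The fields $\xi_2/\delta$ range over a fixed precompact subset of $C^R(Q)$. So there is a field $p$, in $\mathfrak g$ on each piece, with $\|\xi_2-p\|_R\le\varepsilon\delta/6$ and $\|p\|_P\le C\delta$. Here $C$ does not depend on $\delta$. Fix $\delta\le\theta/(2C)$, and then take $\eta_0$ small. For $\eta\le\eta_0$,
$$\mathcal Rf=F\circ\big(\id+\tfrac\eta2(X+p)+\tfrac\eta2(\xi_1-p)\big)\quad\text{on }Q.$$
We have $X+p\in\B$ by \eqref{eq:X}. Also $\|\xi_1-p\|_R\le\delta$ and $\|\xi_1-p\|_{R-1}\le\varepsilon\delta$. This proves the claim.

\emph{Convergence.} If $\eta_0$ is small, $\mathscr V_{\eta_0}$ is a $C^R$-neighborhood of $F\circ\exp(\eta_0w)$. For $f$ in it, we obtain maps
$$f_k=\mathcal R^kf=F\circ(\id+\eta_ku_k+\xi_k)\in\mathscr V_{\eta_k},\qquad\eta_k=2^{-k}\eta_0 .$$
Hence $f_k\to F$ in $C^R(Q)$. Each chart $\psi h$ maps a fixed real cube, containing $Q$ and $F(Q)$ in its interior, into $Q$. So the charts can be composed, and $f_k=\Psi_k^{-1}f^{n_k}\Psi_k$.

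Finally, let $R<j\le r$ with $j$ finite, and suppose $\|\xi_k\|_{j-1}\to0$. By \eqref{eq:LY} and the bound on $p$, for large $k$,
$$[\xi_{k+1}]_j\le\tfrac12[\xi_k]_j+C_j'\big(\|\xi_k\|_{j-1}+\eta_k\big).$$
So $[\xi_k]_j\to0$. By induction, $f_k\to F$ in $C^r(Q)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmB}}
Let $f$ be as in Theorem~\ref{thm:conv}, and let $G\in\Gamma_m$. Apply Proposition~\ref{prop:sim} to $(G,0)$ on a polydisc containing $\D$. It gives $(\psi,n)$ with $\psi^{-1}F^n\psi=G$ on $\D$, and the corresponding orbits lie in the core. Therefore
$$\psi^{-1}f_k^n\psi\longrightarrow G\quad\text{in }C^r(\D).$$
These maps are renormalized iterates of $f$, in the charts $\Psi_k\circ\psi$. By Lemma~\ref{lem:approx}(2), $f$ is $C^r$-universal.

The map $F\circ\exp(\eta_0w)$ is an orientation-preserving embedding of a neighborhood of the disjoint boxes forming $Q$. By isotopy extension, its restriction to $Q$ extends to a compactly supported smooth diffeomorphism $F_*$ of $\R^m$. In case (V), Moser's theorem allows us to take $F_*$ volume-preserving. Conjugate by a homothety so that $Q$ and the support of $F_*$ lie in the interior of $\D$. We obtain a $C^R$-open set $\mathscr O$ of embeddings of $\D$, containing $F_*|_\D$, in which every $C^r$-map is $C^r$-universal. Moreover, all orbits and charts involved stay in $\D$.

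Let $\mathscr U$ be the set of $C^R$-diffeomorphisms of $\M$, volume-preserving in case (V), that have a renormalized iterate in $\mathscr O$.
\begin{itemize}[leftmargin=0.7cm]
\item It is open, because a fixed renormalized iterate depends continuously on the map.
\item It is non-empty, because $F_*$ can be transplanted into a small ball of $\M$.
\item It contains every $C^r$-universal map with $r\ge R$, because $\mathscr O$ is a neighborhood of a smooth embedding.
\item Each $C^r$-map in $\mathscr U$ is $C^r$-universal. Indeed, the renormalized iterates of its iterate in $\mathscr O$, constructed above, are also renormalized iterates of the map itself.
\end{itemize}
This proves Theorem~\ref{thmA} and the first part of Theorem~\ref{thmB}. In case (V) the group $\Gamma_m$ consists of polynomial automorphisms. By Lemma~\ref{lem:approx}(2) one of them lies in $\mathscr O$, which proves the second part.\qed

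\subsection{Proof of Corollary~\ref{corC}}
Fix one of the listed types of invariant set and an integer $l$. There is a smooth orientation-preserving embedding of $\D$ with normally hyperbolic cycles of this type and of periods $1,\dots,l$, all in the interior of $\D$. They persist under $C^1$-small perturbations. So a single iterate $f^n$ has $l$ such cycles, with distinct periods. Sets on the same $f$-orbit have the same period under $f^n$. Hence $f$ has at least $l$ distinct cycles of this type, and (1) follows.

Turaev proved that there are $C^r$-universal diffeomorphisms supported in a given ball and arbitrarily $C^r$-close to the identity \cite[Theorem~2]{Tur15}. His charts are of class $C^r$, and they may be approximated by smooth ones. By Theorem~\ref{thmA} these diffeomorphisms belong to $\mathscr U$, which proves (2).\qed

\begin{thebibliography}{FMT07}

\bibitem[AL92]{AL92} E.~Anders\'en and L.~Lempert. On the group of holomorphic automorphisms of $\C^n$. \emph{Invent. Math.}, 110:371--388, 1992.

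\bibitem[AST17]{AST17} M.~Asaoka, K.~Shinohara and D.~Turaev. Degenerate behavior in non-hyperbolic semigroup actions on the interval: fast growth of periodic points and universal dynamics. \emph{Math. Ann.}, 368:1277--1309, 2017.

\bibitem[BCP21]{BCP21} P.~Berger, S.~Crovisier and E.~Pujals. Germ-typicality of the coexistence of infinitely many sinks. arXiv:2103.16697.

\bibitem[BD03]{BD03} C.~Bonatti and L.~J. D\'iaz. On maximal transitive sets of generic diffeomorphisms. \emph{Publ. Math. IH\'ES}, 96:171--197, 2003.

\bibitem[Ber16]{Ber16} P.~Berger. Generic family with robustly infinitely many sinks. \emph{Invent. Math.}, 205:121--172, 2016.

\bibitem[Ber17]{Ber17} P.~Berger. Emergence and non-typicality of the finiteness of the attractors in many topologies. \emph{Proc. Steklov Inst. Math.}, 297:1--27, 2017.

\bibitem[BR19]{BR21} P.~G. Barrientos and A.~Raibekas. Robust degenerate unfoldings of cycles and tangencies. arXiv:1907.01089.

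\bibitem[BR21]{BR21b} P.~G. Barrientos and A.~Raibekas. Berger domains and Kolmogorov typicality of infinitely many invariant circles. arXiv:2102.07962.

\bibitem[FMT07]{FMT07} M.~Field, I.~Melbourne and A.~T\"or\"ok. Stability of mixing and rapid mixing for hyperbolic flows. \emph{Ann. of Math.}, 166:269--291, 2007.

\bibitem[G\'ac01]{Gac01} P.~G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.}, 103:45--267, 2001.

\bibitem[GTS07]{GTS07} S.~Gonchenko, D.~Turaev and L.~Shilnikov. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \emph{Nonlinearity}, 20:241--275, 2007.

\bibitem[Moo91]{Moo91} C.~Moore. Generalized shifts: unpredictability and undecidability in dynamical systems. \emph{Nonlinearity}, 4:199--230, 1991.

\bibitem[MT26]{MT26} D.~Mints and D.~Turaev. High order tangencies, paratangencies, and universal dynamics. arXiv:2611.29561.

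\bibitem[New79]{New79} S.~E. Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES}, 50:101--151, 1979.

\bibitem[Pal00]{Pal00} J.~Palis. A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque}, 261:335--347, 2000.

\bibitem[PS96]{PS96} C.~Pugh and M.~Shub. Stable ergodicity and partial hyperbolicity. In \emph{International Conference on Dynamical Systems (Montevideo, 1995)}, pages 182--187. Longman, 1996.

\bibitem[Tur03]{Tur03} D.~Turaev. Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps. \emph{Nonlinearity}, 16:123--135, 2003.

\bibitem[Tur15]{Tur15} D.~Turaev. Maps close to identity and universal maps in the Newhouse domain. \emph{Comm. Math. Phys.}, 335:1235--1277, 2015. Numbering as in arXiv:1009.0858.

\bibitem[VK03]{VK03} L.~Viola and E.~Knill. Robust dynamical decoupling of quantum systems with bounded controls. \emph{Phys. Rev. Lett.}, 90:037901, 2003.

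\end{thebibliography}

\end{document}
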